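\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}
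\newcommand{\Img}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Resonances of Weyl chamber flows]{On the resonances of Weyl chamber flows with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Weyl chamber flow over a compact locally symmetric space has a discrete joint spectrum of Ruelle--Taylor resonances.
We construct this spectrum for non-compact congruence quotients of any rank, such as the space of unimodular lattices.

The cusps cut the Weyl chamber by finitely many additional walls.
Each of the resulting subchambers has a discrete set of resonances of finite multiplicity,
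and we prove that discreteness fails across every additional wall.
For $\SL_d(\Z)$, tuples of zeros of the Riemann zeta function give resonances.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The resonances of a hyperbolic flow are the complex frequencies that occur in its correlation functions.
They were introduced by Pollicott and Ruelle in the 1980s \cite{Po,Ru}.
For an Anosov flow on a compact manifold they are the eigenvalues of the generator on
anisotropic spaces of distributions \cite{BuL,FS}.

Guedes Bonthonneau, Guillarmou, Hilgert and Weich extended this theory to Anosov actions of higher rank
on compact manifolds \cite{GGHW}.
The resonances now form a joint spectrum in the sense of Taylor, and their main theorem is that it is discrete.
The basic example is the Weyl chamber flow, that is, the action of a maximal split torus $A$ of a semisimple group $G$
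on $\Gamma\bs G/M$. For cocompact $\Gamma$, Hilgert, Weich and Wolf \cite{HWW} related its resonances to the spectrum
of the invariant differential operators, extending the work of Dyatlov, Faure and Guillarmou on hyperbolic manifolds \cite{DFG}.

Less is known without compactness.
Guedes Bonthonneau and Weich constructed resonances for geodesic flows on manifolds with hyperbolic cusps \cite{GW}.
Guedes Bonthonneau, Lefeuvre and Weich pointed out that no spectral theory was available for Weyl chamber flows
on non-compact spaces of higher rank \cite[\S1.1]{GLW}.
They provided one for Anosov subgroups, where the volume is infinite and the spectrum is a hypersurface.
This leaves open the case of non-uniform lattices, beginning with $\SL_3(\Z)$.

In this paper we settle that case for congruence lattices.
The answer differs from the compact one, since the direct analogue of the theorem of \cite{GGHW} is false for $\SL_3(\Z)$.
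Each maximal parabolic $\Q$-subgroup determines a Weyl group orbit of hyperplanes in the Lie algebra $\fa$ of $A$.
We call them \emph{cusp walls}. They cut the Weyl chambers into \emph{cusp chambers}.
For $\SL_d(\Z)$ the cusp walls are given by $\sum_{i\in I}H_i=0$, where $I$ is a non-empty proper subset of $\{1,\dots,d\}$.
We show that every cusp chamber has a discrete resonance spectrum with finite multiplicities,
and that the corresponding statement fails for every larger cone.

To make sense of both assertions we need a definition that does not depend on a choice of function space.
As in \cite{GGHW,GGW}, we average the action against a test function $\chi$ supported in the chamber.
The resonances are then read off from the asymptotics of the powers of the averaged operator.
Afterwards we construct Hilbert spaces on which they form the Taylor spectrum.

The proof uses Eisenstein series instead of microlocal analysis.
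It rests on a finiteness statement: the constant coefficient differential operators on $\fa$ that
make the correlations decay at a prescribed exponential rate form an ideal of finite codimension.
There are two ingredients.
The first is a uniform estimate, based on the Casselman--Osborne lemma, which disposes of all but a compact part of the automorphic spectrum.
The second is a shift of contour in that compact part.
The shift is modelled on the residue calculus of Langlands \cite{Lan}, while its dependence on a chamber
is that of the Jeffrey--Kirwan residue \cite{JK,BV}.
As only a compact piece of the contour moves, no bounds for Eisenstein series in vertical strips and no zero-free regions are required.

The results are stated in \S\ref{sec: prelim}.
In \S\ref{sec: criterion} we formulate the criterion that reduces the existence of resonances to the finiteness statement.
Its proof is in the appendix.
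The origin of the cusp walls is illustrated for $\SL_3$ in \S\ref{sec: SL3}.
The uniform estimates are proved in \S\ref{sec: estimates} and the finiteness statement in \S\ref{sec: finite}.
The construction is completed in \S\ref{sec: conclusion}.
In \S\ref{sec: walls}, which is independent of the preceding proofs, we show that no cusp wall can be removed.
The zeros of the zeta function appear in \S\ref{sec: zeta}.

Two matters are left aside. We do not estimate the number of resonances in large regions.
Nor do we treat non-congruence lattices, although for arithmetic groups the congruence hypothesis serves only
to quote the theory of Eisenstein series in its adelic form.

\section{Preliminaries and statement of main results} \label{sec: prelim}

\subsection{General notation}

Let $\GG$ be a simply connected semisimple group over $\Q$, none of whose $\Q$-simple factors is compact over $\R$.
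Let $G=\GG(\R)$, let $K_f$ be a compact open subgroup of $\GG(\A_f)$, and put $\Gamma=\GG(\Q)\cap K_f$.
By strong approximation,
\[
\X:=\Gamma\bs G=\GG(\Q)\bs\GG(\A)/K_f.
\]
We write $R$ for right translation and $(\cdot,\cdot)$ for the inner product of $L^2(\X)$.

Fix a minimal parabolic $\Q$-subgroup and a maximal $\Q$-split torus in it.
Let $\fa$ be the Lie algebra of a maximal $\R$-split torus containing the latter, and let $A=\exp\fa$.
Let $\theta$ be a Cartan involution that acts by $-1$ on $\fa$, let $K=G^\theta$,
let $M$ be the centralizer of $A$ in $K$, and let $W=N_K(A)/M$.
The Killing form $\langle\cdot,\cdot\rangle$ identifies $\fa$ with $\fa^*$.
For a standard parabolic $\Q$-subgroup $P=LU$, let $\fa_P\subset\fa$ be the Lie algebra of
the maximal $\Q$-split torus in the center of $L$, and let $A_P=\exp\fa_P$.

\begin{definition}
A \emph{cusp wall} is a hyperplane $w\fa_P^\perp\subset\fa$, where $w\in W$ and $P$ is a standard maximal parabolic $\Q$-subgroup.
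A \emph{cusp chamber} is a connected component of the complement in $\fa$ of the root hyperplanes and the cusp walls.
\end{definition}

Given a cusp chamber $\Ch$, the positive roots are those that are positive on $\Ch$.
They define the nilpotent subalgebras $\fn$ and $\bar\fn=\theta\fn$, and the half sum $\rho$ (with multiplicities).

Let $\U(\fg)$ be the complex enveloping algebra and $\fz$ its center.
We write $\fn^k\subset\U(\fg)$ for the span of the products of $k$ elements of $\fn$, and similarly $\bar\fn^k$.
Let $\fh=\ft\oplus\fa$, with $\ft\subset\fm$, be a Cartan subalgebra and $W_\C$ its complex Weyl group.
We regard $z\in\fz$ as a $W_\C$-invariant polynomial $z(\Lambda)$ on $\fh_\C^*$ by the Harish-Chandra isomorphism.
The Killing form on $i\ft\oplus\fa$ gives a Hermitian norm $|\cdot|$ on $\fh_\C^*$.

Let $\Sch(\X)$ be the Fr\'echet space of smooth functions on $\X$ that are rapidly decreasing together with all their derivatives.
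Let $\Sch$ be the subspace of $M$-invariant functions and $\Sch'$ its anti-dual, the space of $M$-invariant tempered distributions.
For operators $T_n:\Sch\to\Sch'$ we write $T_n=O(c_n)$ if there is a continuous seminorm $p$ on $\Sch$, independent of $n$, such that
\[
|(T_nf,g)|\le c_n\,p(f)p(g),\qquad f,g\in\Sch.
\]

The convolution algebra $\mathcal E'(\fa)$ of compactly supported distributions acts on $\Sch$ and $\Sch'$.
For $\psi\in\mathcal E'(\fa)$ and $\nu\in\fa_\C^*$ we write
\[
R(\psi)=\int_\fa\psi(H)R(e^H)\,dH,\qquad\hat\psi(\nu)=\int_\fa\psi(H)e^{\nu(H)}\,dH.
\]
We identify a polynomial $q$ on $\fa_\C^*$ with an element of $\U(\fa)$, and with the distribution supported at $0$ whose transform is $q$.
The ideal of polynomials vanishing at $\nu$ is denoted by $J_\nu$.

\subsection{Eisenstein series} \label{sec: eis}

Let $P=LU$ be standard, possibly equal to $\GG$.
The non-zero weights $\beta$ of $\fa_P$ on $\fg$ will be called the roots of $\fa_P$.
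A \emph{root function} is a function on $\fa_{P,\C}^*$ of the form $\langle\lambda,\beta\rangle-c$ with $c\in\C$.

Let $\sigma$ be an isotypic component of the discrete spectrum of $L^2(A_PL(\Q)\bs L(\A))$.
Let $I_\sigma$ be the Hilbert space of $K_f$-fixed vectors in the representation induced from $\sigma$, in the compact picture.
We only consider $\sigma$ with $I_\sigma\ne0$.
For $\lambda\in\fa_{P,\C}^*$ the group $G$ acts on $I_\sigma$ by a representation $\pi_\lambda$, and
\begin{equation} \label{eq: growth}
\pi_\lambda(x^{-1})^*=\pi_{-\bar\lambda}(x),\qquad\norm{\pi_\lambda(e^H)}\le e^{|\Re\lambda|\,|H|}.
\end{equation}
Its infinitesimal character is $\Lambda_\sigma+\lambda$, where $\Lambda_\sigma\in\fh_\C^*$ vanishes on $\fa_P$.
The Fr\'echet space $I_\sigma^\infty$ of smooth vectors is the space of $K$-smooth vectors, so it is independent of $\lambda$.
The action of $\U(\fg)$ on it is polynomial in $\lambda$.
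We use the following facts about the Eisenstein series $E(v,\lambda)$, $v\in I_\sigma^\infty$.

\begin{enumerate}[label=(E\arabic*)]
\item \label{E1}
For every ball in $\fa_{P,\C}^*$ centered at $0$ there is a product $D$ of root functions, without zeros on $i\fa_P^*$,
such that $D(\lambda)E(\cdot,\lambda)$ is a holomorphic family on that ball of continuous intertwining maps
from $(\pi_\lambda,I_\sigma^\infty)$ to the tempered distributions on $\X$.
For $K$-finite vectors, the continuation, the form of the singularities and the holomorphy on $i\fa_P^*$ are due to Langlands \cite{Lan,MW}.
See also \cite[Theorem 2.3]{BL} for the first two.
The extension to smooth vectors is due to Lapid \cite{Lap}; see also \cite{BK,Wa}.

\item \label{E2}
For $f\in\Sch(\X)$ define $f_\sigma(\lambda)$ by $(f_\sigma(\lambda),v)=(f,E(v,-\bar\lambda))$.
Then, for suitable Haar measures \cite{Lan,MW},
\[
(f,g)=\sum_{P,\sigma}\int_{i\fa_P^*}(f_\sigma(\lambda),g_\sigma(\lambda))\,d\lambda.
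\]

\item \label{E3}
For every $r_0$ there are only finitely many pairs $(P,\sigma)$ with $|\Lambda_\sigma|\le r_0$.
Indeed, the lowest $K$-types of irreducible representations with bounded infinitesimal character form a finite set \cite{Vo}.
For a fixed $K$-type and level, the Casimir operator on the discrete spectrum has only finitely many eigenvalues,
counted with multiplicity, in any bounded set \cite{BG}.
\end{enumerate}

The map $f\mapsto f_\sigma(\lambda)$ intertwines $R$ with $\pi_\lambda$.
By \ref{E1}, for every closed ball there is a product $D_\sigma$ of root functions, without zeros on $i\fa_P^*$, such that
\begin{equation} \label{eq: ftilde}
\tilde f(\lambda)=D_\sigma(\lambda)f_\sigma(\lambda)
\end{equation}
is holomorphic near the ball with values in $I_\sigma^\infty$.
Moreover, each seminorm of $\tilde f(\lambda)$ is bounded on the ball by a continuous seminorm of $f$.
To see this, note that the uniform boundedness principle gives such a bound for one negative $K$-Sobolev norm.
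Applying it to the images of $f$ under the powers of the Laplacian of $K$ gives all the others.

\subsection{The main results}

\begin{theorem} \label{thm: main}
Let $\Ch$ be a cusp chamber.
There is a unique family of continuous operators $\Pi_\nu:\Sch\to\Sch'$, $\nu\in\fa_\C^*$, commuting with $A$,
such that $\Pi_\nu$ is annihilated by a power of $J_\nu$ and the following holds.
\begin{enumerate}
\item \label{part: exp}
For every $\chi\in C_c^\infty(\Ch)$ and $0<\eps<1$, only finitely many $\nu$ satisfy $\Pi_\nu\ne0$ and $|\hat\chi(\nu)|\ge\eps$, and
\[
R(\chi)^n=\sum_{|\hat\chi(\nu)|\ge\eps}R(\chi)^n\,\Pi_\nu+O(\eps^n),\qquad n\ge0.
\]
\end{enumerate}
Let $\Res(\Ch)=\{\nu\mid\Pi_\nu\ne0\}$ be the set of \emph{resonances}. Then, in addition:
\begin{enumerate}[resume]
\item \label{part: disc}
The set $\Res(\Ch)$ is closed and discrete, and $\Re\nu\le0$ on $\Ch$ for every resonance $\nu$.
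\item \label{part: rank}
Each $\Pi_\nu$ has finite rank. Its image is annihilated by $\fn^k$ for some $k$, and by an ideal of finite codimension in $\fz$.
\item \label{part: taylor}
For every $\chi$ and $\eps$ as above there is a Hilbert space $\Sch\subset\Hil\subset\Sch'$, with continuous inclusions and $\Sch$ dense,
on which $A$ acts continuously and $R(\chi)$ has essential spectral radius at most $\eps$.
Let $\Hil^\infty$ be its space of $A$-smooth vectors.
If $|\hat\chi(\nu)|>\eps$, then the Koszul complex $\Hil^\infty\otimes\bigwedge\fa^*$ of the operators $R(H)-\nu(H)$, $H\in\fa$,
has finite-dimensional cohomology, and this cohomology is non-zero if and only if $\nu\in\Res(\Ch)$.
\end{enumerate}
\end{theorem}

Every bounded subset of $\fa_\C^*$ lies in a region $|\hat\chi|>\eps$.
Thus, part \eqref{part: taylor} identifies $\Res(\Ch)$ with a Taylor spectrum.
By part \eqref{part: rank}, the wave front set of a resonant state lies in the annihilator of $\fm+\fa+\fn$, as in the compact case.

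The second result shows that the cusp walls are necessary, already for compactly supported observables.

\begin{theorem} \label{thm: walls}
Let $H_0\in\fa$ be a regular element lying on a cusp wall, and let $\mathcal O$ be a neighborhood of $H_0$.
Then there exist $\chi\in C_c^\infty(\mathcal O)$ and $f,g\in C_c^\infty(\X)^M$ such that
\begin{equation} \label{eq: genfun}
\sum_{n\ge0}(R(\chi)^nf,g)\,t^n
\end{equation}
does not continue meromorphically to any disc $|t|<r$ with $r>1$.
In particular, $R(\chi)$ has essential spectral radius at least $1$ on every Banach space
that contains $C_c^\infty(\X)^M$, embeds continuously in the distributions, and is preserved by $R(\chi)$.
\end{theorem}

\begin{corollary}
Let $\Ch'$ be an open convex cone in a Weyl chamber.
An expansion as in part \eqref{part: exp} of Theorem \ref{thm: main} exists for $\Ch'$ if and only if $\Ch'$ lies in a cusp chamber.
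It exists for a full Weyl chamber if and only if $\fa_P$ is spanned by a root of $\fa$ for every standard maximal parabolic $\Q$-subgroup $P$.
\end{corollary}

Indeed, such an expansion makes \eqref{eq: genfun} meromorphic on $\C$, and a hyperplane without regular elements is a root hyperplane.
For example, the full Weyl chamber has a discrete spectrum for $\operatorname{Sp}_4(\Z)$ and $G_2(\Z)$.
It does not for $\SL_d(\Z)$ with $d\ge3$.
Nor does it for Hilbert modular groups of degree at least two, whose cusp walls are $\sum_i\pm H_i=0$.

The third result exhibits resonances that are produced by the cusps.

\begin{theorem} \label{thm: zeta}
Let $\Gamma=\SL_d(\Z)$ and let $\Ch$ be a cusp chamber in the standard Weyl chamber.
Let $\beta_1,\dots,\beta_{d-1}$ be positive roots such that $\Ch$ lies in the cone spanned by the coroots $\beta_i^\vee$.
Let $s_1,\dots,s_{d-1}$ be non-trivial zeros of the Riemann zeta function, and define $\lambda_0$ by $\lambda_0(\beta_i^\vee)=s_i-1$.
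If $\lambda_0(\alpha^\vee)\notin\{0,\pm1\}$ for all roots $\alpha$, then $\lambda_0-\rho\in\Res(\Ch)$.
\end{theorem}

For instance, the hypotheses hold for every $\Ch$ if the $\beta_i$ are the simple roots and the $s_i$ lie in the upper half-plane.

\section{A criterion for the existence of resonances} \label{sec: criterion}

Let $\Ch$ be a cusp chamber, $\KK$ a non-empty finite subset of $C_c^\infty(\Ch)$, and $0<\eps<1$.
Denote by $\KK^n$ the set of convolution products of $n$ elements of $\KK$, with $\KK^0=\{\delta_0\}$.

\begin{definition}
A distribution $\psi\in\mathcal E'(\fa)$ is \emph{$(\KK,\eps)$-negligible} if
$R(\phi)R(\psi)=O(\eps^n)$ uniformly in $n\ge0$ and $\phi\in\KK^n$.
\end{definition}

Since $\mathcal E'(\fa)$ acts on $\Sch$ by continuous operators, the negligible distributions form an ideal.
We allow $\KK$ to have several elements in order to compare different test functions.

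\begin{proposition}[Criterion] \label{prop: criterion}
Suppose that for all $\KK$ and $\eps$, the $(\KK,\eps)$-negligible polynomials have finite codimension in the polynomial ring.
Then there is a unique family $\Pi_\nu$ satisfying the assertions of Theorem \ref{thm: main} up to and including part \eqref{part: exp}.

Moreover, let $\chi\in C_c^\infty(\Ch)$ and $0<\vartheta<|\hat\chi(\nu)|$.
Then there are polynomials $q_n$ of bounded degree, with coefficients $O(\vartheta^{-n})$, such that
\begin{equation} \label{eq: limit}
(\Pi_\nu f,g)=\lim_{n\to\infty}(R(\chi)^nR(q_n)f,g),\qquad f,g\in\Sch.
\end{equation}
\end{proposition}

The proof is elementary and is deferred to the appendix.
We record an identity which is used there and elsewhere.
Let $X_1,\dots,X_l$ be a basis of $\fa$. For $\psi\in\mathcal E'(\fa)$ and $\nu\in\fa_\C^*$ there are $\psi_i\in\mathcal E'(\fa)$ such that
\begin{equation} \label{eq: division}
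\psi=\hat\psi(\nu)\delta_0+\sum_i\psi_i*(X_i-\nu(X_i)).
\end{equation}
To obtain it, integrate against $\psi$ the formula
\[
\delta_H-e^{\nu(H)}\delta_0=\int_0^1e^{(1-t)\nu(H)}\,\delta_{tH}*(H-\nu(H))\,dt.
\]
If $\psi$ is a function, then the $\psi_i$ are measures whose supports and total variations are bounded locally uniformly in $\nu$.

\section{An example: \texorpdfstring{$\SL_3$}{SL3}} \label{sec: SL3}

This section is only an illustration and is not used in the proofs.
Let $\Gamma=\SL_3(\Z)$ and consider the Weyl chamber $H_1>H_2>H_3$, where $H_1+H_2+H_3=0$.
Let $\varpi(H)=H_1$ be the fundamental weight of a maximal parabolic subgroup.
The Eisenstein series induced from a fixed $\sigma$ contribute to $(R(e^H)f,g)$
an integral over $s\in i\R$ of matrix coefficients of $\pi_{s\varpi}$.
Deep in the chamber, these have expansions with exponents of the form $s\,w\varpi+c$.
The contribution to $(R(\chi)^nf,g)$ is therefore approximated by integrals
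\[
\int_{i\R}\hat\chi(s\,w\varpi+c)^n\,m(s)\,ds
\]
with $m$ meromorphic.

There are three possibilities for $w\varpi(H)$, namely $H_1$, $H_2$ and $H_3$.
We have $H_1>0$ on the whole Weyl chamber, so in the first case $\hat\chi$ becomes small when the contour moves to the left.
The poles that are crossed give resonances.
In the third case the contour moves to the right.
In the second case the direction depends on the sign of $H_2$ on $\supp\chi$.
If both signs occur, then there is no good direction, and a saddle point can contribute a power $n^{-1/2}$.
The cusp wall $H_2=0$ is the locus where this happens.

In general we have to separate the exponents uniformly in the representation, and to shift several variables in turn.
For the first task we use polynomial identities instead of asymptotic expansions. For the second we use partial fractions.

\section{Uniform estimates} \label{sec: estimates}

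From now until the end of \S\ref{sec: finite} we fix $\Ch$, $\KK$ and $\eps$ as in \S\ref{sec: criterion}.
Let $Q_+$ be the additive monoid generated by the positive roots of $\fa$.

\subsection{An identity in the enveloping algebra}

The following is a form of the Casselman--Osborne lemma \cite{CO1}.

\begin{lemma} \label{lem: CO}
For every $k\ge1$ there is a finite set $\Xi_k\subset\fh_\C^*$, with $\xi|_\fa\in\rho+Q_+$ for all $\xi\in\Xi_k$, such that for all $z\in\fz$
\[
p_z:=\prod_{\xi\in\Xi_k}(z-z_\xi)^k\ \in\ \bar\fn^k\U(\fg)+\U(\fg)\fm.
\]
Here $z_\xi\in\U(\fa)$ is the polynomial $\nu\mapsto z(\nu+\xi)$.
\end{lemma}

\begin{proof}
Let $V=\U(\fg)/\U(\fg)\fm$ and $V_j=\bar\fn^jV$.
On $V$ the left action of $\fm$ agrees with the adjoint action, so it is locally finite and semisimple.
For an irreducible $\fm$-module $\tau$, let $\Lambda_\tau\in\ft_\C^*$ be its infinitesimal character.
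By the definition of the Harish-Chandra homomorphism, $z$ acts on the $\tau$-isotypic part $(V_0/V_1)[\tau]$ as $z_{\Lambda_\tau+\rho}$.

Multiplication gives a surjection
\[
\bar\fn_\C^{\otimes j}\otimes V_0/V_1\to V_j/V_{j+1},
\]
which commutes with $\fm+\fa$ and with $\fz$ (acting on the second factor).
It is surjective on $\fm$-invariants.
The invariants on the left lie in the sum of the spaces $(\bar\fn_\C^{\otimes j})_{-\mu}\otimes(V_0/V_1)[\tau]$,
where $-\mu$ is a weight of $\fa$ in $\bar\fn^{\otimes j}$ and the dual of $\tau$ occurs in $\bar\fn_\C^{\otimes j}$.
On such a space $z$ acts as $z_\xi$ with $\xi=\Lambda_\tau+\rho+\mu$.
Let $\Xi_k$ consist of all $\xi$ that arise for $j<k$.
Then $\prod_\xi(z-z_\xi)$ maps $V_j^\fm$ into $V_{j+1}^\fm$ for $j<k$. Apply its $k$-th power to the class of $1$.
\end{proof}

\subsection{A seminorm on smooth vectors} \label{sec: N}

Let $b\ge0$ and put $a(H)=\min_{\alpha>0}\alpha(H)$.
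Since $a$ is positive on $\Ch$, we can choose $k\ge1$ such that
\begin{equation} \label{eq: k}
\int_\fa|\chi(H)|\,e^{b|H|-k\,a(H)}\,dH\le\eps,\qquad\chi\in\KK.
\end{equation}

Let $\pi$ be a continuous representation of $G$ on a Hilbert space such that $\norm{\pi(e^H)}\le e^{b|H|}$ for all $H\in\fa$.
The representation $\pi^*(x)=\pi(x^{-1})^*$ satisfies the same bound.
Let $\norm{\cdot}_s$ and $\norm{\cdot}^*_s$ be the Sobolev norms of order $s\ge0$ for $\pi$ and $\pi^*$,
defined by a fixed basis of $\fg$. For a smooth vector $v$ put
\[
\norm{v}_{-k}=\sup_{\norm{v'}_k^*\le1}|(v,v')|,\qquad
N(v)=\sup_{n\ge0}\ \max_{\phi\in\KK^n}\ \eps^{-n}\norm{\pi(\phi)v}_{-k}\in[0,\infty].
\]
If $\psi$ is a measure supported in a fixed compact subset of $\fa$, with total variation $\norm{\psi}_1$, then
\begin{equation} \label{eq: measure}
\norm{\pi(\psi)v}_{-k}\le C\norm{\psi}_1\norm{v}_{-k}.
\end{equation}
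Here and in the next lemma, the constants are independent of $\pi$ and $v$.

\begin{lemma} \label{lem: N}
Let $v$ be an $M$-invariant smooth vector.
\begin{enumerate}
\item \label{N1} For every $z\in\fz$ there are $C$ and $s$ such that $N(\pi(p_z)v)\le C\norm{v}_s$.
\item \label{N2} If $|\hat\chi(\nu)|\le\eps/2$ for all $\chi\in\KK$, then
\[
N(v)\le\norm{v}+C\sum_iN\big((\pi(X_i)-\nu(X_i))v\big),
\]
where $C$ is bounded locally uniformly in $\nu$.
\item \label{N3} There are $r_0$, $C$ and $s$ such that $N(v)\le C\norm{v}_s$
whenever $\pi$ has an infinitesimal character $\Lambda$ with $|\Lambda|\ge r_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a product of $k$ root vectors in $\bar\fn$, of total weight $-\mu$.
Then $\mu\ge ka$ on $\Ch$, and $\pi(\phi)\pi(Y)=\pi(Y)\pi(e^{-\mu}\phi)$.
By \eqref{eq: k}, $\norm{\pi(e^{-\mu}\phi)}\le\eps^n$ for $\phi\in\KK^n$.
Hence $N(\pi(Y)u)\le C\norm{u}$ for every smooth vector $u$. The first part now follows from Lemma \ref{lem: CO}.

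For the other parts let $x_n=\max_{\phi\in\KK^n}\eps^{-n}\norm{\pi(\phi)v}_{-k}$, so that $x_0\le\norm v$.
Applying \eqref{eq: division} to one factor of $\phi$ and using \eqref{eq: measure}, we get
\[
x_{n+1}\le\tfrac12x_n+C\sum_iN\big((\pi(X_i)-\nu(X_i))v\big).
\]
This gives the second part.

For the third, fix a finite set of generators of $\fz$. They define a proper map on $\fh_\C^*$.
Thus, if $|\Lambda|$ is large, then $\omega=z(\Lambda)$ is large for one of the generators $z$.
With $e=k\,\#\Xi_k$ we have $\pi(p_z)=\omega^e(1-\pi(q_\omega))$,
where $q_\omega$ is a polynomial of bounded degree with coefficients $O(|\omega|^{-1})$. Therefore
\[
\pi(\chi)v=\pi(q_\omega*\chi)v+\omega^{-e}\pi(\chi)\pi(p_z)v,\qquad\chi\in\KK.
\]
Since $\chi$ is smooth, $\norm{q_\omega*\chi}_1=O(|\omega|^{-1})$.
By \eqref{eq: measure}, we get $x_{n+1}\le\frac12x_n+N(\pi(p_z)v)$ once $|\omega|$ is large enough.
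We conclude by the first part.
\end{proof}

\section{Finite codimension} \label{sec: finite}

In this section we verify the hypothesis of the criterion.

\begin{theorem} \label{thm: finite}
The $(\KK,\eps)$-negligible polynomials have finite codimension.
\end{theorem}

We call a quantity that depends on $n$, on $\phi\in\KK^n$ and on $f,g\in\Sch$ \emph{small}
if it is bounded by $\eps^np(f)p(g)$ for a continuous seminorm $p$.
The seminorm may depend on the polynomial $q$ under consideration.

\subsection{Reduction to one family} \label{sec: reduction}

Let $q$ be a polynomial. By \ref{E2},
\[
(R(\phi)R(q)f,g)=\sum_{P,\sigma}\int_{i\fa_P^*}B_\sigma(\lambda)\,d\lambda,\qquad
B_\sigma(\lambda)=(\pi_\lambda(\phi)\pi_\lambda(q)f_\sigma(\lambda),g_\sigma(-\bar\lambda)).
\]
The function $B_\sigma$ is meromorphic, and $\pi_\lambda(q)f_\sigma(\lambda)$ is $M$-invariant.

Apply part \eqref{N3} of Lemma \ref{lem: N} with $b=1$, and let $r_0$ be the resulting constant. There is $s$ such that
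\begin{equation} \label{eq: large}
|B_\sigma(\lambda)|\le C\eps^n\norm{f_\sigma(\lambda)}_s\norm{g_\sigma(-\bar\lambda)}_s^*
\qquad\text{if }|\Re\lambda|\le1,\ |\Lambda_\sigma+\lambda|\ge r_0,
\end{equation}
with $C$ independent of $\sigma$ and $\lambda$.
By the Cauchy--Schwarz inequality and \ref{E2}, the total contribution of any part of the spectrum
on which $|\Lambda_\sigma+\lambda|\ge r_0$ is small.
Now $|\Lambda_\sigma+\lambda|^2=|\Lambda_\sigma|^2+|\lambda|^2$.
In view of \ref{E3}, it remains to prove the following.

\begin{proposition} \label{prop: family}
Fix $(P,\sigma)$ and write $\fb=\fa_P^*$.
There exist a ball $\mathcal B\subset\fb$ centered at $0$ of radius $r_1\ge r_0$, a finite set $\Sigma\subset\fa_\C^*$ and an integer $m'$, such that
$\int_{i\mathcal B}B_\sigma(\lambda)\,d\lambda$ is small for every $q\in\bigcap_{\nu\in\Sigma}J_\nu^{m'}$.
\end{proposition}

Let $r=\dim\fb$. The case $r=0$ is allowed. Then the integral is a single value, and the products of root functions below are empty.

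\subsection{Root bases}

A \emph{root basis} is a basis $\beta_1,\dots,\beta_r$ of $\fb$ consisting of roots of $\fa_P$.
We write $\varpi_1,\dots,\varpi_r\in\fb$ for its dual basis.
Let $W_\fb$ be the set of $w\in W_\C$ such that $w\fb\subset\fa^*$.
The second part of the next lemma is the only place where we use that $\Ch$ avoids the cusp walls.

\begin{lemma} \label{lem: roots}
\begin{enumerate}
\item If $w,w'\in W_\C$ have different restrictions to $\fb$, then $\{\lambda\in\fb\mid w\lambda=w'\lambda\}$ is orthogonal to a root of $\fa_P$.
The same is true for $\{\lambda\in\fb\mid w\lambda\in\fa^*\}$ if $w\notin W_\fb$.
\item For every root basis and every $w\in W_\fb$, each $w\varpi_i$ has a constant non-zero sign on $\Ch$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\lambda\in\fb$ is orthogonal to no root of $\fa_P$.
Its stabilizer in $W_\C$ is generated by the reflections that it contains, and these fix $\fb$ pointwise.
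Hence $w\lambda\ne w'\lambda$.
The first subspace is therefore covered by finitely many root hyperplanes, so it lies in one of them.
For the second subspace, note that $w\lambda\in\fa^*$ if and only if $w\lambda=\theta w\theta\lambda$, and that $\theta w\theta\in W_\C$.

The line spanned by $\varpi_i$ is cut out of $\fb$ by roots.
Thus, its centralizer is a Levi subgroup of a maximal parabolic $\Q$-subgroup.
It follows that $w\varpi_i$ is conjugate under $\GG(\C)$ to an element of $\fa_{P'}$ for a standard maximal $P'$.
Two elements of $\fa$ that are conjugate under $\GG(\C)$ are conjugate under $W$,
because a closed Weyl chamber of $\fa$ lies in a closed chamber for $W_\C$.
Hence the kernel of $w\varpi_i$ is a cusp wall.
\end{proof}

We say that a root basis is \emph{adapted to $w$} if every $w\varpi_i$ is positive on $\Ch$.
By the lemma, any root basis can be made adapted to a given $w\in W_\fb$ by changing signs.

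We will also need the standard decomposition into partial fractions (cf.\ \cite{BV}).

\begin{lemma} \label{lem: PF}
Let $D$ be a product of root functions. Then $1/D$ is a linear combination of functions
$\prod_{i=1}^r(\langle\lambda,\beta_i\rangle-c_i)^{-m_i}$, where $(\beta_i)$ is a root basis, $m_i\ge0$,
and the root functions with $m_i>0$ divide $D$.
\end{lemma}

\begin{proof}
Suppose that the distinct factors $u_1,\dots,u_t$ of $D$ have linearly dependent linear parts, say $\sum\gamma_iu_i=\gamma_0$ with $\gamma_1\ne0$.
If $\gamma_0\ne0$, multiply $1/D$ by a high power of $1=\sum\gamma_iu_i/\gamma_0$.
Otherwise, multiply it by $1=-\sum_{i>1}\gamma_iu_i/(\gamma_1u_1)$ repeatedly.
In both cases expand one factor at a time, and stop expanding a term as soon as one of the $u_i$ disappears from its denominator.
This expresses $1/D$ through reciprocals of products with fewer distinct factors.
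By induction we reach independent linear parts, which we complete to a root basis.
\end{proof}

\subsection{Choice of constants} \label{sec: constants}

The order of the following choices matters.
For $\chi\in\KK$, $\mu\in Q_+$ and $c\in\fa_\C^*$ with $|c|\le|\Lambda_\sigma|+|\rho|+1$,
the functions $\chi e^{c-\mu}$ are bounded in the $C^1$ norm.
Integration by parts gives $|\hat\chi(\nu+c-\mu)|\le C/|\nu|$ whenever $\Re\nu\le0$ on $\Ch$, with $C$ independent of $\mu$ and $c$.
Therefore, there is $T_0>0$ with the following property.
For every $w\in W_\fb$, every root basis adapted to $w$, and all $\chi$, $\mu$, $c$ as above,
\begin{equation} \label{eq: far}
\Big|\hat\chi\Big(\sum_i\zeta_i\,w\varpi_i+c-\mu\Big)\Big|\le\frac\eps2
\qquad\text{if }\Re\zeta_i\le0\text{ for all $i$ and }\max_i|\zeta_i|\ge T_0.
\end{equation}

Next, choose $r_1\ge r_0$ such that $|\sum\zeta_i\varpi_i|\le r_1$ for every root basis whenever all $|\zeta_i|\le2(T_0+1)$.
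This defines $\mathcal B$.
Let $\Omega\subset\fb_\C$ be the closed ball of radius $r_1+1$ centered at $0$, and define $D_\sigma$ and $\tilde f$ for $\Omega$ as in \eqref{eq: ftilde}.

Finally, take $b=r_1+1$ and choose $k$ satisfying \eqref{eq: k}.
By \eqref{eq: growth}, Lemma \ref{lem: N} applies to $\pi_\lambda$ for all $\lambda\in\Omega$.
We write $N_\lambda$ for the corresponding seminorm.

\subsection{Separation of the exponents}

Let $\C[\lambda,\nu]$ be the ring of polynomials on $\fb_\C\times\fa_\C^*$.
For $h$ in this ring, let $h_\lambda$ be the operator $\pi_\lambda(h(\lambda,\cdot))$ on $I_\sigma^\infty$.
It preserves the $M$-invariant vectors.
Let $\mathcal I$ be the ideal generated by the polynomials
\[
\prod_{\xi\in\Xi_k}\big(z(\Lambda_\sigma+\lambda)-z(\nu+\xi)\big)^k,\qquad z\in\fz.
\]
By part \eqref{N1} of Lemma \ref{lem: N}, for every $h\in\mathcal I$ there is a continuous seminorm $p$ on $I_\sigma^\infty$ such that
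\begin{equation} \label{eq: inI}
N_\lambda(h_\lambda v)\le p(v),\qquad\lambda\in\Omega,\ v\in(I_\sigma^\infty)^M.
\end{equation}

Let $\ell_1,\dots,\ell_t:\fb_\C\to\fa_\C^*$ be the distinct affine maps of the form
\[
\ell_j(\lambda)=\big(w_j(\Lambda_\sigma+\lambda)-\xi_j\big)|_\fa,\qquad w_j\in W_\fb,\ \xi_j\in\Xi_k.
\]
Let $\mathcal I_j$ be the ideal of the graph of $\ell_j$. It is generated by the functions $\nu(X_i)-\ell_j(\lambda)(X_i)$.

\begin{lemma} \label{lem: split}
There exist a product $D_1$ of root functions, polynomials $e_1,\dots,e_t\in\C[\lambda,\nu]$ and an integer $m$ such that
\[
D_1(\lambda)=\sum_je_j(\lambda,\nu),\qquad e_j\,\mathcal I_j^m\subset\mathcal I.
\]
\end{lemma}

\begin{proof}
Let $(\lambda,\nu)$ be a zero of $\mathcal I$.
Since $\fz$ is not a finite union of proper subspaces, there is one $\xi\in\Xi_k$ such that $z(\Lambda_\sigma+\lambda)=z(\nu+\xi)$ for all $z$.
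That is, $\nu+\xi=w(\Lambda_\sigma+\lambda)$ for some $w\in W_\C$.
If $w\in W_\fb$, then $(\lambda,\nu)$ lies on one of the graphs.
If not, then by Lemma \ref{lem: roots} this relation confines $\lambda$ to the zero set of a root function depending only on $w$ and $\xi$.
By the same lemma, for $i\ne j$ the set where $\ell_i=\ell_j$ is empty or lies in the zero set of a root function.
Let $D_0$ be the product of all these root functions.

In $\C[\lambda,\nu][D_0^{-1}]$ the ideals $\mathcal I_j$ are pairwise comaximal,
and $\prod_j\mathcal I_j^m\subset\mathcal I$ for some $m$ by the Nullstellensatz.
The Chinese remainder theorem gives $1=\sum e_j'$ with $e_j'\in\prod_{i\ne j}\mathcal I_i^m$.
Multiply by a high power $D_1$ of $D_0$.
\end{proof}

Applying part \eqref{N2} of Lemma \ref{lem: N} $m$ times with $\nu=\ell_j(\lambda)$, and then \eqref{eq: inI},
we find a continuous seminorm $p$ such that for $v\in(I_\sigma^\infty)^M$
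\begin{equation} \label{eq: ej}
N_\lambda((e_j)_\lambda v)\le p(v)\qquad
\text{if }\lambda\in\Omega\text{ and }|\hat\chi(\ell_j(\lambda))|\le\eps/2\text{ for all }\chi\in\KK.
\end{equation}

\subsection{Proof of Proposition \ref{prop: family}}

For $h\in\C[\lambda,\nu]$ put
\[
\Phi[h](\lambda)=(\pi_\lambda(\phi)\,h_\lambda\tilde f(\lambda),\tilde g(-\bar\lambda)).
\]
This function is holomorphic near $\Omega$, and it is $\C[\lambda]$-linear in $h$.
By \eqref{eq: inI} it is uniformly small on $\Omega$ if $h\in\mathcal I$. By Lemma \ref{lem: split},
\[
B_\sigma=\frac1D\sum_j\Phi[e_jq],\qquad D(\lambda)=D_1(\lambda)D_\sigma(\lambda)\overline{D_\sigma(-\bar\lambda)},
\]
and $D$ is a product of root functions.

We first move the contour off the zeros of $D$.
Choose $\eta\in\fb$ with $|\eta|\le1$, in general position, so that $D$ has no zeros on $\eta+i\fb$.
We take it so close to $0$ that $D_\sigma(\lambda)D_\sigma(-\bar\lambda)$ has no zeros on $[0,1]\eta+i\mathcal B$.
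By Stokes's theorem, the integrals of $B_\sigma$ over $i\mathcal B$ and $\eta+i\mathcal B$ differ by an integral over
$[0,1]\eta+i\,\partial\mathcal B$. The latter is small by \eqref{eq: large}.

By Lemma \ref{lem: PF}, it remains to consider finitely many integrals
\begin{equation} \label{eq: term}
\int_{\eta+i\mathcal B}\frac{\Phi[e_jq](\lambda)}{\prod_i(\zeta_i-a_i)^{m_i}}\,d\zeta_1\cdots d\zeta_r,
\qquad\zeta_i=\langle\lambda-\eta,\beta_i\rangle.
\end{equation}
Here $\Re a_i\ne0$, and $(\beta_i)$ is a root basis, which we may take to be adapted to $w_j$.
None of these data depend on $q$. In these coordinates
\[
\ell_j(\lambda)=\sum_i\zeta_i\,w_j\varpi_i+c-\mu,\qquad c=(w_j\Lambda_\sigma)|_\fa+w_j\eta-\rho,\quad\mu\in Q_+.
\]
Hence, by \eqref{eq: far} and \eqref{eq: ej}, the numerator of \eqref{eq: term} is uniformly small on
\[
\Omega_{\rm far}=\{\lambda\in\Omega\mid\Re\zeta_i\le0\text{ for all $i$, and }\max_i|\zeta_i|\ge T_0\}.
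\]

Choose $T\in[T_0,T_0+1]$ such that no $a_i$ lies on the boundary of the rectangle $\mathcal R=[-T,0]+i[-T,T]$.
By the choice of $r_1$, the product $\mathcal R^r$ lies in $\Omega$, and the box $[-iT,iT]^r$ lies in $\eta+i\mathcal B$.
The complement of the box in $\eta+i\mathcal B$ is contained in $\Omega_{\rm far}$, so its contribution to \eqref{eq: term} is small.
Write the segment $[-iT,iT]$ as $\partial\mathcal R-\gamma$, where $\gamma$ consists of the other three sides, and expand the $r$-fold product.
Every term containing a factor $\gamma$ is a compact chain in $\Omega_{\rm far}$ that avoids the poles. Its contribution is small as well.

We are left with the integral over $(\partial\mathcal R)^r$.
Let $\lambda_*$ be the point with coordinates $\zeta_i=a_i$, and let $\nu_*=\ell_j(\lambda_*)$. Since
\[
\nu-\nu_*=(\nu-\ell_j(\lambda))+\sum_i(\zeta_i-a_i)\,w_j\varpi_i,
\]
every $q\in J_{\nu_*}^{m+\sum m_i}$ can be written as
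\[
q=h_0+\sum_i(\zeta_i-a_i)^{m_i}h_i,\qquad h_0\in\mathcal I_j^m,\quad h_i\in\C[\lambda,\nu].
\]
For $i\ge1$ the integrand corresponding to $h_i$ is holomorphic in $\zeta_i\in\mathcal R$, so its integral vanishes.
The term corresponding to $h_0$ is small because $e_jh_0\in\mathcal I$.
We take for $\Sigma$ the set of all the points $\nu_*$, and for $m'$ the largest of the exponents $m+\sum m_i$.
This proves Proposition \ref{prop: family}, and hence Theorem \ref{thm: finite}. \qed

\section{Conclusion of the proof of Theorem \ref{thm: main}} \label{sec: conclusion}

Theorem \ref{thm: finite} and Proposition \ref{prop: criterion} give the existence and uniqueness of the $\Pi_\nu$, together with part \eqref{part: exp}.

\subsection{Location of the resonances}

The open sets $\{|\hat\chi|>\eps\}$ cover $\fa_\C^*$, and each contains finitely many resonances. Thus, $\Res(\Ch)$ is closed and discrete.

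Suppose that $\Re\nu(H)>0$ for some $H\in\Ch$.
Take $\chi$ concentrated near $H$, with $\norm{\chi}_1=1$ and $|\hat\chi(\nu)|>1$.
Then we can take $\vartheta>1$ in \eqref{eq: limit}.
Since $R(\chi)$ is a contraction of $L^2(\X)$, we get $\Pi_\nu=0$. This proves part \eqref{part: disc}.

\subsection{Finite multiplicity}

Fix $\nu$, and choose $\chi$ and $\vartheta$ as in \eqref{eq: limit}.
Choose $k$ such that $\int|\chi|e^{-ka}\le\vartheta/2$.
If $Y$ is a product of $k$ root vectors in $\fn$, of total weight $\mu$, then
\[
R(Y)R(\chi)^nR(q_n)f=R(e^{-\mu}\chi)^nR(Y)R(q_n)f.
\]
The $L^2$ norm of the right-hand side is $O(2^{-n})$.
Hence the image of $\Pi_\nu$, viewed as a space of tempered distributions on $\X$, is annihilated by $\fn^k$.
It is also annihilated by $\fm$ and by a power of $J_\nu$.

These three sets generate a left ideal of finite codimension in $\U(\fp)$, where $\fp=\fm+\fa+\fn$.
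Let $V_0$ be the quotient. The module $\U(\fg)\otimes_{\U(\fp)}V_0$ has a finite filtration by generalized Verma modules,
so it is annihilated by an ideal $I$ of finite codimension in $\fz$. Therefore $I$ annihilates $\Img\Pi_\nu$.

Let $\mathcal A_I$ be the space of all tempered distributions on $\X$ that are annihilated by $I$.
Its $K$-finite elements are automorphic forms, and its $K$-isotypic parts are finite-dimensional by Harish-Chandra's theorem \cite[Theorem 1]{HC}.
Let $V$ be the space of $K$-finite elements of $\Sch(\X)$, modulo those that are orthogonal to $\mathcal A_I$.
Then $V$ is an admissible $(\fg,K)$-module annihilated by an ideal of finite codimension in $\fz$, so it is finitely generated.
By \cite{CO2} it is finitely generated over $\U(\fn)$, and so $V/\fn^kV$ is finite-dimensional.
As the $K$-finite functions are dense in $\Sch(\X)$, the image of $\Pi_\nu$ embeds in the anti-dual of $V/\fn^kV$.
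This proves part \eqref{part: rank}.

\subsection{The Taylor spectrum}

Write $F=R(\chi)$. Choose $\eps_2\in(\eps/2,\eps)$ different from $|\hat\chi(\nu)|$ for all resonances $\nu$. Let
\[
\Pi=\sum_{|\hat\chi(\nu)|>\eps_2}\Pi_\nu,\qquad\mathcal F=\Pi\Sch=\bigoplus_{|\hat\chi(\nu)|>\eps_2}\Img\Pi_\nu.
\]
The topology of $\Sch$ is defined by $L^2$ Sobolev norms weighted by powers of a height function, and $A$ acts continuously on each of the completions.
Let $\Hil_0\subset\Sch'$ be the anti-dual of such a completion, of sufficiently high order and weight.
By part \eqref{part: exp}, applied with $\eps/2$, there are $\eps_1<\eps_2$ and a continuous seminorm $p$ such that
\[
\norm{F^n(f-\Pi f)}_{\Hil_0}\le\eps_1^n\,p(f),\qquad f\in\Sch.
\]

Let $\Hil_1$ be the Hilbert space of all $u\in\Hil_0$ with
\[
\norm{u}_{\Hil_1}^2:=\sum_{n\ge0}\eps_2^{-2n}\norm{F^nu}_{\Hil_0}^2<\infty.
\]
The group $A$ acts continuously on $\Hil_1$, and $F$ has norm at most $\eps_2$ there.
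In particular, $\Hil_1\cap\mathcal F=0$.
The space $\Sch$ embeds continuously in $\Hil_1\oplus\mathcal F\subset\Sch'$. Let $\Hil$ be its closure.

On $\Hil_1\oplus\mathcal F$, the resolvent of $F$ is holomorphic outside the disc of radius $\eps_2$ and a finite set.
This domain is connected and unbounded, so the resolvent preserves $\Hil$ there.
Hence the spectral projection onto $\mathcal F$ preserves $\Hil$, and
\[
\Hil=(\Hil\cap\Hil_1)\oplus\mathcal F.
\]
This gives the bound on the essential spectral radius.

We finish as in \cite{GGHW}.
By \eqref{eq: division}, $F-\hat\chi(\nu)$ acts by zero on the cohomology of the Koszul complex at $\nu$.
If $|\hat\chi(\nu)|>\eps$, then it is invertible on $\Hil\cap\Hil_1$, with an inverse that commutes with $A$.
Thus, this summand has no cohomology.
The cohomology of the finite-dimensional module $\mathcal F$ is non-zero exactly when $\nu$ is one of its joint eigenvalues,
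that is, when $\Pi_\nu\ne0$. The proof of Theorem \ref{thm: main} is complete. \qed

\section{The cusp walls} \label{sec: walls}

In this section we prove Theorem \ref{thm: walls}.
We first transfer correlations from a model of the cusp to $\X$, and then compute in the model.

Conjugating by $N_K(A)$, we may assume that $H_0\in\fa':=\fa_P^\perp$ for a standard maximal $P=LU$.
In this section $P$, $L$ and $U$ denote the groups of real points, and $\bar U$ is opposite to $U$.
Write $L=L^1\times A_P$, where $L^1\supset M\exp\fa'$ is the common kernel of the absolute values of the rational characters.
Let $\Gamma_P=\Gamma\cap P$. Its image $\Gamma_L$ in $L$ is a lattice in $L^1$.
Let $Z$ be a unit vector in $\fa_P$ and $\delta_P$ the modulus character of $P$.

\subsection{Transfer of correlations}

Let $\X_P=\Gamma_PU\bs G$. For $\Phi,\Phi'\in C_c^\infty(\X_P)$ put
\[
(\Phi,\Phi')_P=\int_{\Gamma_P\bs G}\Phi\,\overline{\Phi'},\qquad
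\Theta_\Phi(x)=\sum_{\gamma\in\Gamma_P\bs\Gamma}\Phi(\gamma x)\in C_c^\infty(\X).
\]
The group $A_P$ acts by $(a\cdot\Phi)(x)=\delta_P(a)^{-1/2}\Phi(ax)$, and this action preserves $(\cdot,\cdot)_P$.
With the same normalization, the center $\fz(\fl)=\C[Z]\otimes\fz(\fl^1)$ of $\U(\fl)$ acts on the left.
Both actions commute with $R$.
The action of $\fz$ through $R$ agrees with its action through the Harish-Chandra embedding $\fz\subset\fz(\fl)$.

The inner product $(\Theta_\Phi,\Theta_{\Phi'})$ is a sum over Bruhat cells, and we wish to isolate the term $(\Phi,\Phi')_P$.
The device below is similar to the way a single term of a constant term is isolated in \cite[\S8.5]{BL}.

\begin{lemma} \label{lem: transfer}
There is an element $\mathfrak d=\sum_{i=0}^eZ^iz_i$ of $\fz(\fl)$, where $z_i\in\fz(\fl^1)$ and $z_e$ is a positive constant, with the following property.
For every $M$-invariant $\Phi\in C_c^\infty(\X_P)$ there are finitely many $f_j,g_j\in C_c^\infty(\X)^M$ such that
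\[
(R(x)\mathfrak d\Phi,\Phi)_P=\sum_j(R(x)f_j,g_j),\qquad x\in G.
\]
\end{lemma}

\begin{proof}
The polynomial $Q(t)=\prod_{Z'\in W_\C Z}(t-Z')=\sum_jQ_jt^j$ has coefficients $Q_j\in\fz$, and $Q(Z)=0$. Let
\[
\mathfrak d=Q'(Z)=\prod_{Z'\ne Z}(Z-Z')\in\fz(\fl).
\]
The $Z'$ are unit vectors in $i\ft\oplus\fa$.
Thus, the leading coefficient of $\mathfrak d$ as a polynomial in $Z$ is $\prod_{Z'\ne Z}(1-\langle Z,Z'\rangle)>0$.

Let $B(\Phi,\Phi')=(\Theta_\Phi,\Theta_{\Phi'})$ and
\[
\tilde B(\Phi,\Phi')=\sum_j\ \sum_{i+i'=j-1}B\big(Q_jZ^i\Phi,(-Z)^{i'}\Phi'\big).
\]
The forms $B$ and $(\cdot,\cdot)_P$ are $G$-invariant, so $Q_j$ has the same adjoint $Q_j^*\in\fz$ for both. By telescoping,
\[
\tilde B(Z\Phi,\Phi')+\tilde B(\Phi,Z\Phi')=B(Q(Z)\Phi,\Phi')-B\Big(\Phi,\sum_jQ_j^*(-Z)^j\Phi'\Big).
\]
The last operator is the adjoint of $Q(Z)=0$ for $(\cdot,\cdot)_P$, so both terms on the right vanish.
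Hence $\tilde B$ is invariant under the diagonal action of $A_P$.

Given $\Phi$ and $\Phi'$, translate both by an element of $A_P$ that moves their supports far into the cusp.
By reduction theory \cite{Bo}, if $x$ and $\gamma x$ lie over these supports and $\gamma\in\Gamma$, then $\gamma\in\Gamma_P$.
Unfolding shows that $B$ agrees with $(\cdot,\cdot)_P$ on functions with such supports.
It follows that $\tilde B(\Phi,\Phi')=(\mathfrak d\Phi,\Phi')_P$ for the translates.
By invariance, this holds for all $\Phi$ and $\Phi'$. Apply it to the pair $(R(x)\Phi,\Phi)$.
\end{proof}

\subsection{Computation in the model}

The product $\Gamma_L\bs L^1\times A_P\times\bar U$ is an open subset of $\X_P$,
on which the invariant measure is $\delta_P(a)^{-1}\,dl\,da\,d\bar u$. Define $\Phi$, supported in this subset, by
\[
\Phi(l\,e^{tZ}\bar u)=\delta_P(e^{tZ})^{1/2}\,h(t)\,\varphi(l)\,b(\bar u).
\]
Here $h$, $\varphi$ and $b$ are non-zero, non-negative test functions, and $b(1)>0$.
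We take $\varphi$ right $M$-invariant and $b$ invariant under conjugation by $M$, so that $\Phi$ is $M$-invariant.
For $H=xZ+H'$ with $H'\in\fa'$ we get
\[
C(H):=(R(e^H)\mathfrak d\Phi,\Phi)_P=\mathcal J(H)\sum_{i=0}^e\Psi^{(i)}(x)\,(R(e^{H'})z_i\varphi,\varphi)_{\Gamma_L\bs L^1},
\]
where
\[
\Psi(x)=\int_\R h(t+x)h(t)\,dt,\qquad
\mathcal J(H)=\delta_P(e^H)^{1/2}\int_{\bar U}b(e^{-H}\bar ue^H)\,b(\bar u)\,d\bar u.
\]
Since $\Psi$ has compact support, $C$ is supported in a slab around the cusp wall.

Let $\kappa$ be the linear form that equals $\frac12\sum|\alpha|$ on the Weyl chamber of $H_0$,
the sum being over the roots of $\fa$ in $U$ with multiplicities.
Write $\bar{\mathfrak u}=\bar{\mathfrak u}_+\oplus\bar{\mathfrak u}_-$ for the parts that are expanded and contracted by $\operatorname{Ad}(e^{-H_0})$.
Pass to exponential coordinates and rescale the variable in $\bar{\mathfrak u}_+$. Dominated convergence gives
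\begin{equation} \label{eq: J}
e^{\kappa(H)}\mathcal J(H)\longrightarrow\mathcal J_0:=\int_{\bar{\mathfrak u}_+}b\circ\exp\int_{\bar{\mathfrak u}_-}b\circ\exp\ >0
\end{equation}
as $\min_\alpha|\alpha(H)|\to\infty$ with $H$ in the Weyl chamber of $H_0$.

\subsection{Proof of Theorem \ref{thm: walls}}

Let $\chi_1$ be an even smooth probability density on $\R$ supported near $0$.
Let $\chi_2$ be a smooth probability density on $\fa'$ supported near $H_0$. For $\tau\in\R$ put
\[
\chi(xZ+H')=e^{\kappa(xZ+H')+i\tau x}\,\chi_1(x)\,\chi_2(H').
\]
If the supports are small, then $\chi\in C_c^\infty(\mathcal O)$.
The convolution power $\chi^{*n}$ is given by the same formula with $\chi_1^{*n}$ and $\chi_2^{*n}$.

By the local limit theorem, $\sqrt n\,\chi_1^{*n}$ converges locally uniformly to a constant $c_1>0$.
The Fourier transform of $\chi_2$ has absolute value less than $1$ away from the origin.
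By the spectral theorem, $R(\chi_2)^n$ therefore converges strongly on $L^2(\Gamma_L\bs L^1)$
to the orthogonal projection $\mathbb E$ onto the vectors fixed by $\exp\fa'$.
Finally, \eqref{eq: J} holds uniformly for $x\in\supp\Psi$ and $H'\in\supp\chi_2^{*n}$ as $n\to\infty$. Hence
\[
\lim_{n\to\infty}\sqrt n\int_\fa\chi^{*n}(H)\,C(H)\,dH
=c_1\mathcal J_0\int_\R\Psi(x)e^{i\tau x}\,dx\ \sum_{j=0}^e(-i\tau)^j\,(\mathbb Ez_j\varphi,\varphi).
\]
The constants are fixed vectors and $\int\varphi>0$, so $(\mathbb E\varphi,\varphi)>0$.
Thus, the last sum is a non-zero polynomial in $\tau$, and we can choose $\tau$ so that the limit is not zero.

By Lemma \ref{lem: transfer}, we have $\sum_j(R(\chi)^nf_j,g_j)\sim c\,n^{-1/2}$ with $c\ne0$.
The generating function of this sequence is asymptotic to $c\sqrt\pi\,(1-t)^{-1/2}$ as $t\uparrow1$, so it is not meromorphic at $t=1$.
Therefore, one of the pairs $(f_j,g_j)$ has the required property.
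If the essential spectral radius of $R(\chi)$ were less than $1$ on a Banach space as in the theorem,
then $(1-tR(\chi))^{-1}$, and with it \eqref{eq: genfun}, would be meromorphic in a disc of radius greater than $1$.
This gives the last assertion. \qed

\section{The zeros of the zeta function} \label{sec: zeta}

We now prove Theorem \ref{thm: zeta}.
The argument extends the relation between long closed horocycles and poles of Eisenstein series found by Zagier and Sarnak \cite{Za,Sa}.
Let $U_0$ and $\bar U_0$ be the upper and lower unipotent subgroups of $G=\SL_d(\R)$, and let $\Gamma_0=\Gamma\cap U_0$.
Write $\lambda_\alpha=\lambda(\alpha^\vee)$ and $\nu_0=\lambda_0-\rho$.

\subsection{The Eisenstein series}

Let $E(\lambda)$ be the spherical Eisenstein series for the Borel subgroup, and let $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$.
Put $E^*(\lambda)=E(\lambda)\prod_{\alpha>0}\xi(1+\lambda_\alpha)$. Its constant term along $U_0$ is \cite{Lan}
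\[
\sum_{w\in W}e^{w\lambda+\rho}\prod_{\alpha>0}\xi(1+(w\lambda)_\alpha).
\]
This is holomorphic at $\lambda_0$, and hence so is $E^*$ \cite[I.4.10]{MW}.
The exponents $w\lambda_0$ are distinct.
When $\Re w\lambda_0$ is dominant the coefficient is non-zero, since $\xi$ has no zeros in $\Re s\ge1$.
Thus $E^*(\lambda_0)\ne0$, and we can fix a $K$-invariant $g\in C_c^\infty(\X)$ with $(E^*(\lambda_0),g)\ne0$. Let
\[
g_0(H)=\int_{\Gamma_0\bs U_0}\overline{g(ue^{-H})}\,du,\qquad\mathcal M(\nu)=\int_\fa g_0(H)e^{-\nu(H)}\,dH.
\]
By unfolding, the second integral converges absolutely for $\Re\nu=\rho$,
and $\mathcal M(\nu)$ is a non-zero constant multiple of $(E(\nu+\rho),g)$.

\subsection{Correlations}

Suppose that $\nu_0\notin\Res(\Ch)$.
Choose $\chi\in C_c^\infty(\Ch)$ and $0<\eps<1$ with $|\hat\chi(\nu_0)|>\eps$, and then $k$ such that $\int|\chi|e^{-ka}\le\eps$.
Let $b_1\in C_c^\infty(\fa)$ satisfy $\hat b_1(\nu_0)\ne0$.
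Let $b_2\in C_c^\infty(\bar U_0)$ have integral $1$ and vanishing moments of orders $1,\dots,k-1$ in exponential coordinates.
Push forward the measure $b_1(H')b_2(\bar u)\,du\,dH'\,d\bar u$ on $\Gamma_0\bs U_0\times\fa\times\bar U_0$
by the local diffeomorphism $(u,H',\bar u)\mapsto\Gamma ue^{-H'}\bar u$, and average over $M$.
The result has a density $f\in C_c^\infty(\X)^M$.

For $H\in\Ch$ we have $\bar ue^{-H}=e^{-H}(e^H\bar ue^{-H})$, and the second factor is within $O(e^{-a(H)})$ of the identity.
By Taylor's formula,
\[
(R(e^H)f,g)=\int_\fa b_1(H')\,g_0(H+H')\,dH'+O(e^{-ka(H)}).
\]
By Parseval's formula, there is a constant $c\ne0$ such that for every polynomial $q$
\begin{equation} \label{eq: mellin}
(R(\chi)^nR(q)f,g)=c\int_{\Re\nu=\rho}\hat\chi(\nu)^n\,q(\nu)\,\hat b_1(\nu)\,\mathcal M(\nu)\,d\nu+O(\eps^n).
\end{equation}
Since $\nu_0$ is not a resonance, there is a polynomial $q_1$ with $q_1(\nu_0)\ne0$ that annihilates every $\Pi_\nu$ with $|\hat\chi(\nu)|\ge\eps$.
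By Theorem \ref{thm: main}, the left-hand side of \eqref{eq: mellin} is $O(\eps^n)$ whenever $q_1$ divides $q$.

\subsection{The residue}

Use the coordinates $\zeta_i=(\nu-\rho)(\beta_i^\vee)$.
The contour in \eqref{eq: mellin} is $\Re\zeta_i=0$, and the coordinates $a_i$ of $\nu_0$ have negative real parts.
By the assumption on $\Ch$, the basis dual to $(\beta_i^\vee)$ is positive on $\Ch$.
As in \S\ref{sec: constants}, we can choose $T>\max|a_i|$ such that $|\hat\chi|\le\eps$
whenever all $\Re\zeta_i\le0$ and $\max|\zeta_i|\ge T$. Let $\mathcal R=[-T,0]+i[-T,T]$.

The singularities of $\mathcal M$ near $\mathcal R^{d-1}$ lie on finitely many hyperplanes.
Near $\nu_0$, the function $\mathcal M$ is a non-vanishing holomorphic function divided by $\prod_{\alpha>0}\xi(1+(\nu+\rho)_\alpha)$.
The factor with $\alpha=\beta_i$ vanishes along $\zeta_i=a_i$.
Hence there is a polynomial $q_2$ such that
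\[
q_2\,\mathcal M=\frac{h}{\prod_i(\zeta_i-a_i)},
\]
where $h$ is holomorphic near $\mathcal R^{d-1}$ and $h(\nu_0)\ne0$.

Take $q=q_1q_2$ in \eqref{eq: mellin}.
The function $q\hat b_1\mathcal M$ is integrable on the contour, so the part outside the box $[-iT,iT]^{d-1}$ contributes $O(\eps^n)$.
As in the proof of Proposition \ref{prop: family}, we may replace the box by $(\partial\mathcal R)^{d-1}$ with the same error.
By Cauchy's formula, the right-hand side of \eqref{eq: mellin} is then $c'\hat\chi(\nu_0)^n+O(\eps^n)$ with $c'\ne0$.
This contradicts the bound on the left-hand side. \qed

\appendix

\section{Proof of the criterion (Proposition \ref{prop: criterion})}

By the $m$-jet of an entire function at a point we mean its Taylor polynomial of degree less than $m$.
Call $(\KK,\eps,\Sigma,m)$ a \emph{datum} if $\Sigma\subset\fa_\C^*$ is finite and every $\psi\in\mathcal E'(\fa)$
whose transform has zero $m$-jet at all points of $\Sigma$ is $(\KK,\eps)$-negligible.
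By \eqref{eq: division} and the Chinese remainder theorem, these $\psi$ form the ideal generated by $\prod_{\nu\in\Sigma}J_\nu^m$.
Thus, by hypothesis, every pair $(\KK,\eps)$ extends to a datum. We are free to enlarge $\Sigma$ and $m$.

We will use the following observation several times.
If $\psi$ ranges over a fixed finite-dimensional space of negligible distributions, with any norm, then
\begin{equation} \label{eq: obs}
R(\phi)R(\psi)=O(\eps^n\norm{\psi}),\qquad\phi\in\KK^n.
\end{equation}

\subsection*{Construction}
Given $\nu$, choose a datum with $\nu\in\Sigma$ and $\eps<\min_{\chi\in\KK}|\hat\chi(\nu)|$,
and let $\vartheta$ lie strictly between these two numbers.
Fix a space of polynomials that maps isomorphically onto the $m$-jets along $\Sigma$.
For $\phi\in\KK^n$, let $q_\phi$ be the element of this space that has the jet of $1/\hat\phi$ at $\nu$
and zero jet at the other points of $\Sigma$. Its coefficients are $O(\vartheta^{-n})$.
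Put $T_\phi=R(\phi)R(q_\phi)$.

For $\chi\in\KK$, the transform of $\psi_{\chi,\phi}=\chi*q_{\chi*\phi}-q_\phi$ has zero jets along $\Sigma$.
These distributions lie in a fixed finite-dimensional space and have norm $O(\vartheta^{-n})$. By \eqref{eq: obs},
\[
T_{\chi*\phi}-T_\phi=R(\phi)R(\psi_{\chi,\phi})=O((\eps/\vartheta)^n).
\]
Comparing $T_\phi$ and $T_{\phi'}$ with $T_{\phi*\phi'}$, we see that $T_\phi$ converges to a continuous operator $\Pi_\nu$
as $n\to\infty$, uniformly in $\phi\in\KK^n$.

The limit does not depend on the choices.
Indeed, any two data are refined by a third, with larger $\KK$, $\Sigma$ and $m$, and smaller $\eps$.
Let $q'_\phi$ be the polynomials for the refined datum, and let $\phi$ be a product of $n$ elements of the original set $\KK$.
Then $q'_\phi-q_\phi$ is negligible for the original datum, has bounded degree, and has coefficients $O(\vartheta^{-n})$.
By \eqref{eq: obs} the two limits agree. Taking $\KK=\{\chi\}$ gives \eqref{eq: limit}.

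Each $T_\phi$ commutes with $A$, and hence so does $\Pi_\nu$.
If $q\in J_\nu^m$, then $qq_\phi$ is negligible, so $\Pi_\nu R(q)=0$ by \eqref{eq: obs}.
Similarly, if the datum remains a datum when $\nu$ is removed from $\Sigma$, then $q_\phi$ is negligible and $\Pi_\nu=0$.

\subsection*{The expansion}
Given $\chi$ and $\eps$, take a datum $(\{\chi\},\eps/2,\Sigma,m)$ and put $F=R(\chi)$.
By the last remark, every $\nu$ with $\Pi_\nu\ne0$ and $|\hat\chi(\nu)|\ge\eps$ belongs to $\Sigma$.
For $\nu\in\Sigma$ let $e_\nu$ be the interpolating polynomial with jet $1$ at $\nu$ and zero jet at the other points of $\Sigma$.
Then $1-\sum e_\nu$ is negligible, so it suffices to treat each $F^nR(e_\nu)$.

Suppose that $|\hat\chi(\nu)|<\eps$. The distribution $(\chi-\hat\chi(\nu)\delta_0)^{*m}*e_\nu$ is negligible, that is,
\[
F^n(F-\hat\chi(\nu))^mR(e_\nu)=O((\eps/2)^n).
\]
Solving this linear recurrence gives $F^nR(e_\nu)=O(\eps^n)$.

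Suppose that $|\hat\chi(\nu)|\ge\eps$, and take $\vartheta=3\eps/4$. Since $q_{\delta_0}=e_\nu$, we get from \eqref{eq: obs}
\[
F^n\Pi_\nu-F^nR(e_\nu)=\sum_{j\ge0}F^{n+j}R(\psi_{\chi,\chi^{*j}})
=O\Big(\sum_{j\ge0}(\eps/2)^{n+j}\vartheta^{-j}\Big)=O(\eps^n).
\]
The expansion follows.

\subsection*{Uniqueness}
Let $\Delta_\nu$ be the difference of two families with the stated properties.
Fix $\nu_0$, and choose $\chi$ and $\eps$ with $|\hat\chi(\nu_0)|>\eps$.
Then $\sum F^n\Delta_\nu=O(\eps^n)$, where the sum is finite and includes $\nu_0$.
Composing with $R(q)$ for a suitable interpolating polynomial $q$, we get $F^n\Delta_{\nu_0}=O(\eps^n)$.
On the other hand, $(F^n\Delta_{\nu_0}f,g)$ is the product of $\hat\chi(\nu_0)^n$ and a polynomial in $n$.
This polynomial must vanish, and hence $\Delta_{\nu_0}=0$. \qed

\end{document}
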